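\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\sO}{\mathcal O}
\newcommand{\sE}{\mathcal E}
\newcommand{\sF}{\mathcal F}
\newcommand{\sG}{\mathcal G}
\newcommand{\sH}{\mathcal H}
\newcommand{\sQ}{\mathcal Q}
\newcommand{\sV}{\mathcal V}
\newcommand{\fm}{\mathfrak m}
\newcommand{\kk}{\mathbf k}
\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\rk}{rk}

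\begin{document}
\title[Strict nefness in arbitrary characteristic]{Strictly nef exterior powers of the tangent bundle in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth projective variety over an algebraically closed field of any characteristic. We show that $X$ is Fano as soon as one of the bundles $\bigwedge^rT_X$ is strictly nef. This follows from an ampleness criterion for strictly nef divisors, which proves Serrano's conjecture in every dimension and every characteristic, and which also applies to sharply $F$-pure pairs.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}\tableofcontents

\section{Introduction}

\noindent We work over an algebraically closed field $\kk$ of characteristic $p\geqslant0$. A divisor on a projective variety is \emph{strictly nef} if it has positive degree on every curve. A vector bundle $E$ is strictly nef if the tautological divisor on the bundle $\PP(E)$ of rank one quotients is. Mumford found a strictly nef divisor which is not ample (see \cite[Chapter I, Section 10]{Har70}). For complex varieties, the following statement was proposed by Campana and Peternell when $r=n$ (see \cite[Problem 11.4]{CP91}), and by Li, Ou and Yang in general (see \cite[Remark 5.3]{LOY19}).

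\begin{conjecture}\label{conj}
Let $X$ be a smooth projective variety of dimension $n$. If $\bigwedge^rT_X$ is strictly nef for some $1\leqslant r\leqslant n$, then $-K_X$ is ample.
\end{conjecture}

\noindent Over $\mathbb C$, Maeda and Serrano settled the cases $r=n=2$ and $r=n=3$ (see \cite{Mae93}, \cite{Ser95}). The main theorem of \cite{LOY19} says that a complex variety as in the conjecture is rationally connected; a version for klt pairs is in \cite{LOWYZ21}. Building on that theorem, Gachet and Watanabe proved the conjecture over $\mathbb C$ for $r<n$ (see \cite{Gac22}, \cite{Wat22}). These results in higher dimension depend on the analytic structure theory of varieties with nef anticanonical bundle. We prove the conjecture with no restriction on $r$, on $n$, or on the characteristic.

\begin{theorem}\label{main}
Let $X$ be a smooth projective variety of dimension $n$ over an algebraically closed field of arbitrary characteristic. If $\bigwedge^rT_X$ is strictly nef for some $1\leqslant r\leqslant n$, then $X$ is a Fano variety. In particular, $X$ is rationally chain connected.
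\end{theorem}

\noindent The theorem rests on an ampleness criterion which allows singularities. A \emph{pair} $(X,\Delta)$ consists of a normal projective variety and an effective $\Q$-divisor such that $K_X+\Delta$ is $\Q$-Cartier. We call it \emph{mild} on an open subset if it is klt there when $p=0$, and sharply $F$-pure there when $p>0$. A smooth variety with $\Delta=0$ is mild everywhere.

\begin{theorem}\label{criterion}
Let $(X,\Delta)$ be a pair which is mild outside a closed subset $\Sigma$, possibly empty. Let $L$ be a strictly nef Cartier divisor such that $L|_\Sigma$ is ample. Assume that
$$(K_X+\Delta)\cdot\alpha\leqslant0\quad\text{for every }\alpha\in\overline{NE}(X)\text{ with }L\cdot\alpha=0.$$
Then $L$ is ample. In particular, if $(X,\Delta)$ is mild and one of the divisors $\pm(K_X+\Delta)$ is strictly nef, then that divisor is ample.
\end{theorem}

\noindent We give two further applications. For line bundles, the first is Serrano's conjecture \cite{Ser95}. The bound in it is optimal, as $E=\sO_{\PP^n}(1)^{\oplus e}$ shows.

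\begin{theorem}\label{serrano}
Let $E$ be a strictly nef vector bundle of rank $e$ on a smooth projective variety $X$ of dimension $n$. Then $K_X+t\det E$ is ample for every $t>(n+1)/e$.
\end{theorem}

\noindent The second extends \cite[Theorem 1.4]{LOY19} to all characteristics.

\begin{corollary}\label{pn}
A smooth projective variety with strictly nef tangent bundle is a projective space.
\end{corollary}

\noindent In positive characteristic, the closest earlier result is due to Cascini, Tanaka and Xu. They proved that a strictly nef divisor $K_X+\Delta+A$ is ample if $(X,\Delta)$ is strongly $F$-regular and $A$ is ample (see \cite[Theorem 1.1]{CTX15}). Because of the ample summand, this applies to $\pm K_X$ only when bigness is already known. In characteristic zero, the case of Serrano's conjecture with $K_X$ pseudo-effective follows from the generalised abundance theorem of the preprint \cite{Ope26b}.

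To prove Theorem \ref{criterion}, we suppose that $L$ is not ample and single out a subvariety $Z$ on which it is not big. Section \ref{sec-adj} shows that the canonical divisor of the normalization of $Z$ has nonpositive degree on a certain $L$-trivial class. Section \ref{sec-core} shows that this degree is positive.

The scheme of Section \ref{sec-core} is to compare jets at a general point of a $\PP^1$-bundle over $Z\times Z$ with jets over the diagonal. It is due to OpenAI, in the proof of nonvanishing in characteristic zero (see \cite[Sections 7--9]{Ope26a} and the survey \cite{JE26}). The variant with a determinant of ordinary jets appears in \cite{LA26}. We use no theorem from these works. Our contribution consists of the ingredients which make the scheme work without resolution of singularities, Kodaira vanishing, generic smoothness or minimal models. These are an adjunction inequality (Theorem \ref{adj}), a semistability theorem (Theorem \ref{ss}), a multiplicity estimate (Theorem \ref{mult}) and a numerical rigidity lemma (Lemma \ref{rigid}). Other borrowed ideas are credited where they occur.

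\section{Basic properties of nef divisors and jets}

\noindent This section fixes notation and constructs sections with prescribed vanishing. Varieties are integral, subvarieties are closed, and points are closed unless we say otherwise.

Let $Y$ be a normal projective variety of dimension $n$ with smooth locus $U$, and let $\gamma$ be a product of $n-1$ nef divisors. The determinant of a torsion-free sheaf $\sF$ on $U$ is a Weil divisor class on $Y$. The \emph{degree} of $\sF$ is $\det\sF\cdot\gamma$, its \emph{slope} is the degree divided by the rank, and $\mu_{\max}(\sF)$ is the supremum of the slopes of its nonzero subsheaves. Effective divisors have nonnegative degree. For a filtered bundle, $\mu_{\max}$ is at most the largest $\mu_{\max}$ of the graded pieces.

For a line bundle $M$ on $U$ and $l\geqslant1$, let $J_l(M)$ be the bundle of principal parts whose fibre at $x$ is $M\otimes\sO_U/\fm_x^l$. A section $s$ of $M$ has a jet $j_l(s)$, which is a section of $J_l(M)$. We use three standard facts, valid in every characteristic.
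\begin{enumerate}
\item[(J1)] $J_l(M)$ is filtered with graded pieces $M\otimes\Sym^j\Omega_U$, $0\leqslant j<l$. Its rank $\rho$ satisfies $l^n/n!\leqslant\rho\leqslant l^n$, and its determinant is $\rho M+eK_U$ for an integer $0\leqslant e\leqslant\rho l$.
\item[(J2)] If $\ord_xs\geqslant l+m$, then $j_l(s)$ vanishes to order at least $m$ at $x$. Indeed, its coordinates are the Hasse derivatives of $s$ of order less than $l$.
\item[(J3)] Let $D$ be an ample $\Q$-divisor, and let $\varepsilon(D;x)=\inf_{C\ni x}D\cdot C/\mult_xC$ be its Seshadri constant at $x\in U$. If $N<\varepsilon(D;x)$ is a positive integer, then the jets of the sections of $kD$ generate $J_{Nk}(kD)$ at $x$ for all large and divisible $k$. This is Serre vanishing on the blow-up of $x$.
\end{enumerate}

Now let $L$ be a nef Cartier divisor and $A$ an ample Cartier divisor on a projective variety $X$. For a subvariety $V$ of dimension $v$, put
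$$\nu(V)=\max\{i\leqslant v : L^i\cdot A^{v-i}\cdot V>0\}.$$
This is the numerical dimension of $L|_V$. It does not depend on $A$, and it is unchanged by finite surjective pullback. If $W\subseteq V$, then $\nu(W)\leqslant\nu(V)$, because $W$ is a component of a complete intersection in $V$ of members of some $|mA|$. In particular, for $i>\nu(V)$, the class $L^i$ has degree zero on every $i$-cycle of $V$.

When $Z$ is a point, the next proposition is essentially \cite[Section 3.1]{CTX15}. The count along $Z$ is of the kind used to compare notions of numerical dimension (see \cite[Chapter V]{Nak04}). We identify sections with their local equations.

\begin{proposition}\label{param}
Let $Z\subset X$ be a subvariety of codimension $c\geqslant1$ such that $\nu(V)>\nu(Z)$ for every subvariety $V\supsetneq Z$. Let $(R,\fm)$ be the local ring of $X$ along $Z$. For every integer $N\geqslant1$, there are positive integers $k_i,\lambda_i$ and sections $f_i\in H^0(X,k_i(\lambda_iL+A))$, $1\leqslant i\leqslant c$, which form a system of parameters of $R$ and satisfy
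$$f_i\in\fm^{Nk_i}+(f_1,\dots,f_{i-1}).$$
\end{proposition}

\begin{proof}
Put $D=\lambda L+A$, and let $V\supsetneq Z$ be a subvariety of dimension $v$. We claim that for every large $\lambda$, and then for every large $k$, some nonzero section of $kD|_V$ lies in $I_Z^{4Nk}\sO_V(kD)$.

Let $V'\to V$ be the blow-up of $Z$, with exceptional Cartier divisor $E$. Choose $a$ such that $aA$ and $B=aA-E$ are globally generated on $V'$. For $0\leqslant j<4Nk$, the divisor $4NkB+jE$ is globally generated, so $\sO_E(kD-jE)$ embeds in $\sO_E(k(D+4NB))$. By asymptotic Riemann--Roch for nef divisors,
$$h^0(V',kD-4NkE)\geqslant\frac{k^v}{v!}\Big(D^v\cdot V-4Nv\,(D+4NB)^{v-1}\cdot E\Big)-o(k^v).$$
As polynomials in $\lambda$, the first term in the bracket has degree $\nu(V)$, and the second has degree at most $\nu(Z)$ because $E$ maps into $Z$. So the bracket is positive for large $\lambda$. For large $k$ the direct image of $\sO_{V'}(-4NkE)$ is $I_Z^{4Nk}\sO_V$, and the claim follows.

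Suppose that a part $f_1,\dots,f_{i-1}$ of a system of parameters has been constructed, with $i\leqslant c$. Let $\mathfrak a\subset R$ be the ideal it generates, and let $V_1,\dots,V_s$ be the components of its zero locus which contain $Z$. They all contain $Z$ strictly. Choose $\lambda=\lambda_i$ for which the claim holds on every $V_j$. For large $k$, the section found on $V_j$ lifts to some $g_j\in H^0(X,kD)$, and there is $h_j\in H^0(X,kD)$ which vanishes on the other components but not on $V_j$. Then $g=\sum g_jh_j$ is nonzero on each $V_j$, and $g\in\fm^{4Nk}+\sqrt{\mathfrak a}$. Choose $u\geqslant1$ with $(\sqrt{\mathfrak a})^u\subseteq\mathfrak a$, and take $f_i=g^{2u}$ and $k_i=4uk$.
\end{proof}

\begin{corollary}\label{sesh}
If $L$ is strictly nef and $x\in X$ is a smooth point, then $\varepsilon(\lambda L+A;x)$ tends to infinity with $\lambda$.
\end{corollary}

\begin{proof}
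Apply Proposition \ref{param} to $Z=\{x\}$. Given a curve $C$ through $x$, the first $f_i$ which is nonzero on $C$ restricts to an element of $\fm^{Nk_i}\sO_{C,x}$. Hence $(\lambda L+A)\cdot C\geqslant N\mult_xC$ whenever $\lambda\geqslant\max\lambda_i$.
\end{proof}

\section{Adjunction and semistability}\label{sec-adj}

\noindent This section has two parts. The first bounds the canonical degree of a subvariety as in Proposition \ref{param}. The second turns such a bound into a bound for all subsheaves of symmetric differentials.

\subsection{An adjunction inequality}
When $p>0$, the pair $(X,\Delta)$ is \emph{sharply $F$-pure} at a point if $\sO_X\to F^e_*\sO_X(\lceil(p^e-1)\Delta\rceil)$ splits there for some $e\geqslant1$. It then splits for all multiples of $e$ (see \cite{Sch08}).

\begin{theorem}\label{adj}
Let $(X,\Delta)$ be a pair, with a nef Cartier divisor $L$ and an ample Cartier divisor $A$. Let $Z$ be a subvariety of dimension $d$ with normalization $\widetilde Z$, and put $\nu=\nu(Z)$. Assume that $\nu<d$, that $\nu(V)>\nu$ for all subvarieties $V\supsetneq Z$, and that $(X,\Delta)$ is mild on an open set meeting $Z$. Then
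$$K_{\widetilde Z}\cdot L^\nu\cdot A^{d-\nu-1}\leqslant(K_X+\Delta)\cdot L^\nu\cdot A^{d-\nu-1}\cdot Z.$$
\end{theorem}

\noindent We deduce it from the following lemma. The proof combines Schwede's $F$-adjunction \cite{Sch09} with the device, taken from \cite{CTX15}, of choosing new exponents for each power of Frobenius.

\begin{lemma}\label{fadj}
Let $Z\subsetneq X$ be a subvariety of dimension $d\geqslant1$, and assume that $(X,\Delta)$ is mild on an open set meeting $Z$. Let $(R,\fm)$ be the local ring along $Z$, with $\fm$ generated by $b$ elements. Let $f_1,\dots,f_c$ be sections of ample Cartier divisors $M_1,\dots,M_c$ which form a system of parameters of $R$, with $f_i\in\fm^{N_i}+(f_1,\dots,f_{i-1})$ and $N_i\geqslant1$. Then, for every product $\gamma$ of $d-1$ nef divisors on $X$,
$$K_{\widetilde Z}\cdot\gamma\leqslant\Big(K_X+\Delta+\sum_{i=1}^c\frac b{N_i}M_i\Big)\cdot\gamma\cdot Z.$$
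\end{lemma}

\begin{proof}
By continuity we may take the factors of $\gamma$ to be ample $\Q$-divisors. If $p=0$, spread out all the data over a finitely generated $\mathbb Z$-algebra, including $\widetilde Z\to Z$ and the relations in $R$. A general geometric closed fibre has the same intersection numbers. It satisfies the same hypotheses, because a klt pair has strongly $F$-regular, hence sharply $F$-pure, general reductions (see \cite[Corollary 3.4]{Tak04}). So we may assume that $p>0$.

Let $\eta$ be the generic point of $Z$. By duality for Frobenius, for infinitely many $q=p^e$ there is a map
$$F^e_*\sO_X(\lfloor(1-q)(K_X+\Delta)\rfloor)\to\sO_X$$
which is surjective at $\eta$. Choose $\iota\geqslant1$ with $\iota(K_X+\Delta)$ Cartier, and write $q-1=u\iota+v$ with $0\leqslant v<\iota$. Fix a Cartier divisor $A_0$ such that $\sO_X(\lfloor-v(K_X+\Delta)\rfloor+A_0)$ is globally generated for all these $v$. Put $G_q=-u\iota(K_X+\Delta)-A_0$. Then $\sO_X(\lfloor(1-q)(K_X+\Delta)\rfloor)$ is a quotient of a sum of copies of $\sO_X(G_q)$. One of these copies gives a map
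$$\phi:F^e_*\sO_X(G_q)\to\sO_X$$
which is surjective at $\eta$. After trivializing $G_q$ at $\eta$, set
$$I=\{h\in R:\phi(F^e_*(hR))\subseteq\fm\}.$$
This is a proper ideal, and $I\supseteq\fm^{[q]}\supseteq\fm^{bq}$.

Starting from $h_0=1$, define $h_i=h_{i-1}f_i^{a_i}$, where $a_i\geqslant0$ is maximal such that $h_i\notin I$. Then $h_if_j\in I$ for all $j\leqslant i$. It follows that $h_i\in\fm^{a_iN_i}+I$, and so
\begin{equation}\label{exponents}
a_i<bq/N_i.
\end{equation}
Fix $w$ with $\fm^w\subseteq(f_1,\dots,f_c)$, and an ample Cartier divisor $A_1$ with $I_Z(A_1)$ globally generated. Neither depends on $q$. Since $\fm^wh_c\subseteq I$, we can multiply $h_c$ by a product of $w'<w$ sections of $I_Z(A_1)$ to get a section $h$ of $M=\sum a_iM_i+w'A_1$ such that $h\notin I$ and $\fm h\subseteq I$.

Consider the composite
$$F^e_*\sO_X(G_q-M)\xrightarrow{\ h\ }F^e_*\sO_X(G_q)\xrightarrow{\ \phi\ }\sO_X\to\sO_Z.$$
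It is nonzero. It kills $F^e_*I_Z(G_q-M)$ at $\eta$, and hence everywhere. So it induces a nonzero map $F^e_*\sO_Z(G_q-M)\to\sO_Z$. Fix a Cartier divisor $A_2$ on $Z$ which has a nonzero section lying in the conductor of $\widetilde Z\to Z$. Multiplication by this section yields a nonzero map
$$F^e_*\sO_{\widetilde Z}(G_q-M-A_2)\to\sO_{\widetilde Z}.$$
It is $\sO_{\widetilde Z}$-linear, since it is so at $\eta$. By duality, $(1-q)K_{\widetilde Z}-G_q+M+A_2$ is linearly equivalent to an effective divisor on $\widetilde Z$. Intersect it with $\gamma$, divide by $q$, use \eqref{exponents}, and let $q\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{adj}]
If $Z=X$, it suffices to note that $\Delta$ is effective. Otherwise, apply Lemma \ref{fadj} to the sections of Proposition \ref{param}, with $\gamma=L^\nu A^{d-\nu-1}$. As $L\cdot\gamma\cdot Z=0$, the error term is $\frac{bc}NA\cdot\gamma\cdot Z$, whatever the $\lambda_i$ are. Now let $N\to\infty$.
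\end{proof}

\subsection{Semistability of the cotangent sheaf}

\begin{theorem}\label{ss}
Let $Z$ be a normal projective variety of dimension $d$ with smooth locus $U$. Let $L$ be a strictly nef Cartier divisor with $\nu=\nu(Z)<d$, let $A$ be an ample Cartier divisor, and put $\alpha=L^\nu A^{d-\nu-1}$. If $K_Z\cdot\alpha\leqslant0$, then $\det\sF\cdot\alpha\leqslant0$ for every $j\geqslant0$ and every subsheaf $\sF\subseteq\Sym^j\Omega_U$.
\end{theorem}

\begin{lemma}\label{weighted}
Under these assumptions, let $\pi:Z'\to Z$ be a generically finite surjective morphism from a smooth projective variety. Then $\sE=\pi^*\Omega_Z/\mathrm{torsion}$ is semistable of degree zero with respect to $\pi^*\alpha$.
\end{lemma}

\begin{proof}
Let $\sG\subsetneq\sE$ be a saturated subsheaf, possibly zero, with quotient $\sQ$. Divisors lying over $Z\setminus U$ have degree zero. Hence degrees can be computed on the open subset $U'\subseteq\pi^{-1}(U)$ where $\sG$ is a subbundle.

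Let $I$ be the augmentation ideal of the algebra $\pi^*J_l(\sO_U)$ on $U'$, where $l\geqslant2$. Let $I'\subseteq I$ be the preimage of $\sG\subset I/I^2$, and put $\mathfrak a_w=\sum_{a+2b\geqslant w}I^aI'^b$. Locally, choose elements $y_j\in I'$ lifting a basis of $\sG$ and elements $x_i\in I$ lifting a basis of $\sQ$. Give weight $1$ to the $x_i$ and weight $2$ to the $y_j$. Then $\mathfrak a_w$ is spanned by the monomials of weight at least $w$. Filtering by weight and then by $I$-adic order, we see that
$$\mathcal B=\pi^*J_l(M)/\mathfrak a_l\,\pi^*J_l(M)$$
has graded pieces $\pi^*M\otimes\Sym^a\sQ\otimes\Sym^b\sG$ with $a+2b<l$, for any Cartier divisor $M$ on $Z$.

Among the monomials of weight less than $l$, each $x_i$ has average exponent $\frac l{d+1}+o(l)$, and each $y_j$ has average exponent $\frac l{2(d+1)}+o(l)$. These are the coordinates of the barycentre of a simplex. Thus the slope of $\mathcal B$ is
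$$\deg\pi^*M+\frac l{d+1}\Big(\deg\sQ+\frac12\deg\sG\Big)+o(l),$$
with an error term independent of $M$.

Given $N$, choose $\lambda$ by Corollary \ref{sesh} so that $\varepsilon(\lambda L+A;x)>N$ at some $x\in U$. Take $M=k(\lambda L+A)$ and $l=Nk$, with $k$ large and divisible. By (J3), $\mathcal B$ is generically generated by global sections, so its slope is nonnegative. Moreover $\deg\pi^*M=k\deg\pi^*A$, because $L\cdot\alpha=0$. Letting first $k$ and then $N$ tend to infinity, we get $\deg\sQ+\frac12\deg\sG\geqslant0$. In other words,
$$\deg\sG\leqslant2\deg\sE=2(\deg\pi)\,K_Z\cdot\alpha\leqslant0.$$
The case $\sG=0$ gives $\deg\sE=0$, and the general case gives semistability.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ss}]
By \cite{dJ96} there is a morphism $\pi$ as in Lemma \ref{weighted}. If $p>0$, the lemma also applies to its composites with powers of Frobenius, so $\sE$ is strongly semistable.

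We now use the tensor product theorem, which goes back to \cite{RR84}. On a smooth projective variety, with slopes defined by a numerically nontrivial product of nef divisors, a tensor product of strongly semistable sheaves is semistable modulo torsion. See \cite[Theorem 6.1]{Lan04}, and \cite[Theorem 4.2]{GKP16} for $p=0$, where strongly semistable just means semistable. So $\sE^{\otimes j}/\mathrm{torsion}$ is semistable of degree zero. Its quotient $\Sym^j\sE/\mathrm{torsion}$ has degree zero, and is therefore semistable too. A subsheaf $\sF\subseteq\Sym^j\Omega_U$ induces a saturated subsheaf of this quotient of degree at least $(\deg\pi)\det\sF\cdot\alpha$. The theorem follows.
\end{proof}

\section{Multiplicities at general points}

\noindent In this section $\kk$ is uncountable. In characteristic zero, Ein, K\"uchle and Lazarsfeld control multiplicities at a very general point by differentiating a family of divisors in the direction of the parameters (see \cite{EKL95}). This fails when the family depends inseparably on them. We follow their strategy, but we replace the derivative by a Wronskian, whose degree is controlled by the slopes of symmetric differentials.

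\begin{theorem}\label{mult}
For every $n\geqslant1$ there are constants $\kappa_n>0$ and $C_n\geqslant1$ with the following property. Let $Y$ be a normal projective variety of dimension $n$ with smooth locus $U$. Let $H$ be a positive real multiple of an ample Cartier divisor with $H^n=1$, and take degrees with respect to $H^{n-1}$. Assume that
\begin{enumerate}
\item[(a)] $H^{\dim V}\cdot V\geqslant1$ for every subvariety $V$ through a very general point;
\item[(b)] $\mu_{\max}(\Sym^j\Omega_U)\leqslant\kappa_nj$ for all $j\geqslant0$.
\end{enumerate}
Then the following hold.
\begin{enumerate}
\item For every Weil divisor $M$ there is a dense open subset of $U$ at whose points every nonzero section of $M$ has order at most $C_n\deg M$.
\item $\varepsilon(H;x)\geqslant1/C_n$ for general $x$.
\item If $\sV$ is a vector bundle on $U$ with $\mu_{\max}(\sV)\leqslant\mu$, where $\mu\geqslant1$, then $h^0(U,\sV)\leqslant C_n\mu^n\rk\sV$.
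\end{enumerate}
\end{theorem}

\noindent We take $\kappa_n=2^{-n(n+5)}$ and keep the assumptions of the theorem for the rest of the section. Let $\kk_0\subset\kk$ be a countable algebraically closed field of definition of $Y$. Call a point of $Y$ \emph{$\kk_0$-generic} if it lies in no proper closed subset defined over $\kk_0$. We choose $\kk_0$ so large that (a) holds for all subvarieties through such points. Since $\kk$ is uncountable, a subvariety which contains one $\kk_0$-generic point contains a dense set of them.

\begin{lemma}\label{wronski}
Let $M$ be a Weil divisor defined over $\kk_0$ with $H^0(M)\neq0$, and let $m\geqslant1$ be an integer. There are a Weil divisor $M'$ defined over $\kk_0$ and an integer $m'\geqslant1$ such that
$$\frac{\deg M'}{m'}\leqslant2^{n+2}\Big(\frac{\deg M}m+\kappa_n\Big)$$
and such that the following holds. If $x,y$ are $\kk_0$-generic points and some $s\in H^0(M)$ has $\ord_xs\geqslant3m$ and $\ord_ys\leqslant m$, then some $s'\in H^0(M')$ has $\ord_xs'\geqslant m'$ and $s'(y)\neq0$.
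\end{lemma}

\begin{proof}
Let $\sE_k\subseteq J_{km}(kM)$ be the subsheaf generated by the jets of global sections, and let $\rho(k)$ be its rank. It is defined over $\kk_0$, so it is a subbundle near every $\kk_0$-generic point. As $1\leqslant\rho(k)\leqslant(km)^n$, there is a $k$ with $\rho(2k)\leqslant2^{n+1}\rho(k)$. Put $M'=\det\sE_{2k}$ and $m'=km\rho(k)$. By (J1) and (b),
$$\deg M'\leqslant\rho(2k)\,(2k\deg M+2km\kappa_n),$$
which gives the stated inequality.

Choose sections $u_1,\dots,u_{\rho(k)}$ of $kM$ which are linearly independent modulo $\fm_y^{km}$. Then the sections $s^ku_i$ of $2kM$ are linearly independent modulo $\fm_y^{2km}$. Complete their jets to a basis of the fibre of $\sE_{2k}$ at $y$, using jets of other global sections. The exterior product of all these jets is a section $s'$ of $M'$ with $s'(y)\neq0$. Each $s^ku_i$ has order at least $3km$ at $x$. By (J2), its jet vanishes at $x$ to order at least $km$, and this remains true in the subbundle $\sE_{2k}$. Hence $\ord_xs'\geqslant m'$.
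\end{proof}

\begin{lemma}\label{bezout}
Let $M$ be defined over $\kk_0$, and let $W\subseteq H^0(M)$ be a nonzero subspace. Let $V$ be an irreducible component of the common zero locus of $W$ which contains a $\kk_0$-generic point $x$. If all elements of $W$ vanish to order at least $m$ at a general point of $V$, then $\deg M\geqslant m$.
\end{lemma}

\begin{proof}
The base locus of the complete system $|M|$ is defined over $\kk_0$, so it avoids $x$. Let $Y'\to Y$ be the normalized graph of the map given by $|M|$. It is an isomorphism near $x$. Let $P$ be the free moving part of $|M|$ on $Y'$, so that $P\cdot H^{n-1}\leqslant\deg M$. Let $V'$ be the strict transform of $V$, and let $e\geqslant1$ be its codimension.

Cut $Y'$ successively by $e$ general members of $W\subseteq H^0(P)$, discarding at each step the components which do not contain $V'$. These intersections are proper, since $V'$ is a component of the zero locus of $W$. We end with a multiple of $V'$, and the coefficient is at least $m^e$. Since $P$ and $H$ are nef, (a) gives
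$$m^e\leqslant m^e\,H^{n-e}\cdot V\leqslant P^e\cdot H^{n-e}\leqslant(P\cdot H^{n-1})^e\leqslant(\deg M)^e.$$
The third step is the Khovanskii--Teissier inequality with $H^n=1$, which holds in every characteristic (see \cite[Section 1.6.A]{Laz04}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{mult}]
We find a constant for each assertion, and let $C_n$ be the largest.

(1) Choose $\kk_0$ so that the given divisor is defined over it, and fix a $\kk_0$-generic point $x$. For $0\leqslant j<n$ and $c>0$, consider the following statement.
\begin{quote}
$P(j,c)$: there are a divisor $M$ over $\kk_0$ and an integer $m\geqslant1$ with $\deg M\leqslant cm$, such that the common zero locus of $W=\{s\in H^0(M):\ord_xs\geqslant3m\}$ has dimension at most $j$ at $x$.
\end{quote}
We claim that if $\kappa_n\leqslant c<1$ and $P(j,c)$ holds, then $j\geqslant1$ and $P(j-1,2^{n+5}c)$ holds.

Let $V$ be a component through $x$ of the zero locus of $W$. By Lemma \ref{bezout}, there are $s\in W$ and a $\kk_0$-generic point $y\in V$ with $\ord_ys\leqslant m$. In particular $V\neq\{x\}$, so $j\geqslant1$. Take $M'$ and $m'$ from Lemma \ref{wronski}; they do not depend on $V$. The space $W'=\{s'\in H^0(M'):\ord_xs'\geqslant m'\}$ contains a section which is nonzero on $V$. Therefore the common zero locus of $W$ and $W'$ has dimension at most $j-1$ at $x$.

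As $x$ is $\kk_0$-generic, there are $u\in H^0(M)$ and $u'\in H^0(M')$ which do not vanish at $x$. For $s\in W$ and $s'\in W'$, the sections $s^{m'}(u')^{3m}$ and $u^{m'}(s')^{3m}$ of $M''=m'M+3mM'$ have order at least $3mm'$ at $x$. Finally,
$$\frac{\deg M''}{mm'}\leqslant c+3\cdot2^{n+2}(c+\kappa_n)\leqslant2^{n+5}c.$$
This proves the claim.

By the choice of $\kappa_n$, repeated use of the claim shows that $P(n-1,\kappa_n)$ is false. If a nonzero section $s$ of the given divisor $M$ has order $m\geqslant1$ at $x$, then $s^3$ shows that $3\deg M>\kappa_nm$. So (1) holds at $x$ with the constant $C=3/\kappa_n$. It then holds near $x$, since the injectivity of the map from $H^0(M)$ to a fibre of $J_l(M)$ is an open condition.

(2) Let $k$ be large with $kH$ Cartier, and put $W=H^0(kH)$, so that $\dim W\geqslant k^n/(2\cdot n!)$. On a small open set, trivialize $kH$ and choose \'etale coordinates $z_1,\dots,z_n$, with Hasse derivatives $D^a$ for $a\in\mathbb N^n$. Order $\mathbb N^n$ by total degree and then lexicographically. Let $\Gamma$ be the set of smallest exponents in the Taylor expansions of the nonzero elements of $W$ at a general point $x$. Then $\#\Gamma=\dim W$, and $|a|\leqslant Ck$ on $\Gamma$ by (1). As $x$ is general, $a\notin\Gamma$ if and only if $D^a|_W$ is a $\kk(Y)$-linear combination of the $D^{a'}|_W$ with $a'<a$.

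Suppose that $b\notin\Gamma$, and that $b$ and $c$ have disjoint supports. Then $D^cD^b=D^{b+c}$. Applying $D^c$ to the relation for $D^b|_W$ and using the Leibniz rule, we find that $b+c\notin\Gamma$. (This is the argument of the $p$-adic criterion for order sequences; see \cite[Section 1]{SV86}.) Hence $\Gamma$ is stable under projection to the coordinate axes.

Let $w_i$ be the largest $i$-th coordinate occurring in $\Gamma$. From $\#\Gamma\leqslant(w_i+1)(Ck+1)^{n-1}$ we get $w_i\geqslant k/C'$ for large $k$, where $C'=4\cdot n!\,C^{n-1}$. By the previous paragraph, some $s_i\in W$ has smallest monomial $(z_i-z_i(x))^{w_i}$. The sections $s_1,\dots,s_n$ then generate an $\fm_x$-primary ideal, and $\ord_xs_i\geqslant k/C'$. On any curve through $x$ one of them is nonzero. Thus $\varepsilon(H;x)\geqslant1/C'$.

(3) Let $l$ be the least integer greater than $2C\mu$, and put $B=2l^n\leqslant2(3C\mu)^n$. Suppose that $h^0(\sV)>B\rk\sV$. Choose a subsheaf $\sF\subseteq\sV$ of least rank $f$ such that $h^0(\sF)>Bf$. By minimality, $\sF$ is generically generated by its sections. Let $x$ be a general point. The sections of $\sF$ of order at least $l$ at $x$ form a space of dimension greater than $Bf-l^nf=Bf/2$. By minimality again, they generate a subsheaf of rank greater than $f/2$. Taking an exterior product, we obtain a nonzero section of $\det\sF$ whose order at $x$ is at least $lf/2>C\mu f\geqslant C\deg\sF$. This contradicts (1).
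\end{proof}

\section{Positivity of the canonical degree}\label{sec-core}

\noindent The theorem of this section is the counterpart of Theorem \ref{adj}. We first study a $\PP^1$-bundle over $Z\times Z$, and then derive the theorem from a jet determinant on it.

\begin{theorem}\label{core}
Let $Z$ be a normal projective variety of dimension $d$, with a nef Cartier divisor $L$ and an ample Cartier divisor $A$. Put $\nu=\nu(Z)$. Assume that $1\leqslant\nu<d$ and that
\begin{equation}\label{hyp}
\nu(V)=\min\{\nu,\dim V\}\quad\text{for every subvariety }V\subseteq Z.
\end{equation}
Then $K_Z\cdot L^\nu\cdot A^{d-\nu-1}>0$.
\end{theorem}

\noindent A subvariety defined over an extension of $\kk$ specializes to an effective cycle with the same intersection numbers. So the hypotheses survive an extension of $\kk$, and we may assume that $\kk$ is uncountable. Note that $L$ is strictly nef by \eqref{hyp}. For the rest of the section we suppose, for a contradiction, that $K_Z\cdot L^\nu\cdot A^{d-\nu-1}\leqslant0$. We write $U$ for the smooth locus of $Z$.

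\subsection{A projective bundle over the square}
For a divisor $D$ on $Z$, let $D_1,D_2$ be its pullbacks by the projections $p_1,p_2$ of $Z\times Z$. We omit further pullbacks from the notation when no confusion can arise. Let $\Gamma\subseteq Z\times Z$ be a subvariety of dimension $g$, let $a=\dim p_1(\Gamma)$, and let $\Gamma_x$ be the cycle of a general fibre of $\Gamma\to p_1(\Gamma)$. For $\Q$-Cartier $D$, the projection formula gives
\begin{equation}\label{product}
D_1^a\cdot D_2^{g-a}\cdot\Gamma=(D^a\cdot p_1(\Gamma))\,(D^{g-a}\cdot\Gamma_x).
\end{equation}
Put
$$\pi:Y=\PP(\sO(L_1)\oplus\sO(L_2))\to Z\times Z,\qquad n=\dim Y=2d+1.$$
The tautological divisor $\xi$ is nef. The two summands give sections $\sigma_i\in H^0(\xi-L_i)$, whose zero divisors $S_1,S_2$ are disjoint sections of $\pi$. The relative canonical divisor is $-S_1-S_2$.

\begin{lemma}\label{rigid}
Every $d$-dimensional subvariety through a very general point of $Y$ meets $S_1\cup S_2$.
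\end{lemma}

\begin{proof}
Suppose not. The Hilbert scheme has countably many components, so some irreducible family of $d$-dimensional subvarieties disjoint from $S_1\cup S_2$ dominates $Y$. Its members are finite over $Z\times Z$, because $Y\setminus(S_1\cup S_2)$ is affine over $Z\times Z$. Two of them have different images in $Z\times Z$. Joining these, we get a family $\mathcal W\to T^0$ over a smooth curve, whose image in $Z\times Z$ has dimension $d+1$.

Let $T$ be the smooth completion of $T^0$. Let $\overline{\mathcal W}$ be the normalization, in the function field of $\mathcal W$, of the closure of the image of $\mathcal W$ in $Z\times Z\times T$. Over $T^0$ it is the normalization of $\mathcal W$. After a Stein factorization, the fibres of $\overline{\mathcal W}\to T$ are connected, of pure dimension $d$, and finite over $Z\times Z$. The divisor $B$ of $\sigma_2/\sigma_1$ on $\overline{\mathcal W}$ is Cartier, is supported in fibres, and satisfies $B\sim L_1-L_2$.

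We claim that the part of $B$ in any fibre $F$ is a rational multiple of $F$. If not, subtracting a rational multiple of $F$ from that part leaves a nonzero effective $\Q$-Cartier divisor $E$ which misses a component of $F$. By connectedness, some component $F'$ of $F$ meets the support of $E$ without lying in it. So $E|_{F'}$ is nonzero and effective, and $E|_{F'}\equiv(L_1-L_2)|_{F'}$. Put $\beta=(A_1+A_2)^{d-\nu-1}$. Since $L^{\nu+1}$ has degree zero on all $(\nu+1)$-cycles of $Z$,
$$0=(L_1^{\nu+1}-L_2^{\nu+1})\cdot\beta\cdot F'=\sum_{a+b=\nu}L_1^a\cdot L_2^b\cdot\beta\cdot E|_{F'}.$$
But $\beta\cdot E|_{F'}$ pushes forward to the class of a nonzero effective $\nu$-cycle on $Z\times Z$. So the last sum is positive by \eqref{hyp} and \eqref{product}. This proves the claim.

Thus $L_1-L_2\equiv cF$ on $\overline{\mathcal W}$ for some $c\in\Q$, and by symmetry we may assume that $c\geqslant0$. The image of $\overline{\mathcal W}$ in $Z\times Z$ has dimension $d+1$, so it contains a curve contracted by $p_1$. If $C\subset\overline{\mathcal W}$ is a curve mapping onto it, then $0>-L_2\cdot C=cF\cdot C\geqslant0$, which is absurd.
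\end{proof}

\noindent Next we choose a polarization of bounded volume whose ray is close to that of $L$.

\begin{lemma}\label{polar}
For every integer $Q\geqslant2$ and every $\kappa>0$, there is an ample $\Q$-divisor $H$ on $Z$ such that
\begin{enumerate}
\item $1\leqslant H^d\leqslant2$, and $H-QL$ is ample;
\item $H^v\cdot V\geqslant Q$ for every subvariety $V$ of dimension $0<v<d$;
\item $\mu_{\max}(\Sym^j\Omega_U)\leqslant\kappa j$ for all $j$, with respect to each of the classes $\gamma_a=H^{d-1-a}(QL)^a$, $0\leqslant a\leqslant d-1$.
\end{enumerate}
\end{lemma}

\begin{proof}
For small rational $t>0$ put $H=r(L+tA)$, with $r\in\Q_{>0}$ chosen so that $1\leqslant H^d\leqslant2$. As $t\to0$ we have $r\asymp t^{-(d-\nu)/d}\to\infty$, which gives (1).

Intersection numbers of $L$ and $A$ are integers, so $H^v\cdot V\geqslant r^vt^{v-\nu(V)}$. By \eqref{hyp}, this bound is $r^v$ if $v\leqslant\nu$, and is of order $t^{-\nu(d-v)/d}$ if $v>\nu$. It depends only on $v$ and tends to infinity, which gives (2).

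Choose an embedding $\Omega_U\subseteq\sO_U(cA)^{\oplus d}$. It shows that a subsheaf $\sF\subseteq\Sym^j\Omega_U$ has slope at most $c'j$ with respect to every $L^iA^{d-1-i}$, for a constant $c'$. This slope is zero for $i>\nu$. For $i=\nu$ it is nonpositive, by Theorem \ref{ss}. Now
$$\gamma_a=(Q/r)^a\,r^{d-1}\sum_{i=a}^{d-1}\binom{d-1-a}{i-a}t^{d-1-i}L^iA^{d-1-i}.$$
Only the terms with $i<\nu$ can contribute positively. So the $\gamma_a$-slope of $\sF$ is at most $j\cdot O(r^{d-1}t^{d-\nu})=j\cdot O(1/r)$, uniformly in $j$ and $\sF$. This gives (3).
\end{proof}

\begin{lemma}\label{bundle}
With $H$ as above, consider the ample $\Q$-divisor $\sH=H_1+H_2+Q\xi$ on $Y$. There is a constant $c_d\geqslant1$, depending only on $d$, such that
\begin{enumerate}
\item $\sH^n\leqslant c_dQ$;
\item $\sH^w\cdot W\geqslant Q$ for every subvariety $W\subseteq Y$ of dimension $w\geqslant1$ through a very general point;
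\item on $Y^0=\pi^{-1}(U\times U)$, we have $\mu_{\max}(\Sym^j\Omega_{Y^0})\leqslant c_dQ\kappa j$ with respect to $\sH^{n-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We have $\pi_*\xi^{i+1}=\sum_{a+b=i}L_1^aL_2^b$. So for $m=n-1$ and $m=n$, the class $\pi_*\sH^m$ is $Q$ times a sum of monomials of degree $m-1$ in $H_1,QL_1,H_2,QL_2$, and the number of summands depends only on $d$. On $Z$, a monomial of degree $d$ in $H$ and $QL$ has value in $[0,2]$. This proves (1).

(2) By \eqref{product} and Lemma \ref{polar}, every subvariety of $Z\times Z$ has degree at least $1$ with respect to $G=H_1+H_2$. The variety $W$ does not lie in $S_1\cup S_2$. If it meets $S_i$, then $S_i\cdot W$ is a nonzero effective cycle on $S_i\cong Z\times Z$. As $\xi\sim S_i+L_i$, we get
$$\sH^w\cdot W\geqslant Q\,G^{w-1}\cdot\xi\cdot W\geqslant Q\,G^{w-1}\cdot S_i\cdot W\geqslant Q.$$
If $W$ meets neither section, then $L_1\sim L_2$ on $W$. A curve in $W$ contracted by $p_1\pi$ would also be contracted by $p_2\pi$, since $L$ is strictly nef. It would then be a fibre of $\pi$ and would meet $S_1$. So $p_1\pi$ is finite on $W$, and $w\leqslant d$. Lemma \ref{rigid} excludes $w=d$. Hence $\sH^w\cdot W\geqslant H^w\cdot p_1\pi(W)\geqslant Q$.

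(3) The relative cotangent sequence filters $\Sym^j\Omega_{Y^0}$ with graded pieces contained in the bundles $\pi^*\sV$, where $\sV=p_1^*\Sym^a\Omega_U\otimes p_2^*\Sym^b\Omega_U$ and $a+b\leqslant j$. It is therefore enough to consider a saturated subsheaf $\sF\subseteq\pi^*\sV$, say of rank $f$. Write $\det\sF\sim\pi^*B-eS_2$, with $B$ a Weil divisor on $Z\times Z$. Restriction to a general fibre of $\pi$ shows that $e\geqslant0$. Hence
$$\det\sF\cdot\sH^{n-1}\leqslant B\cdot\pi_*\sH^{n-1}.$$

The sheaf $\sF$ is a subbundle at the generic point of $S_1$. Restrict $\det\sF\to\pi^*\bigwedge^f\sV$ to the copy of $\{x\}\times U$ in $S_1$, for general $x$. We find that $B_x=B|_{\{x\}\times U}$ maps nontrivially to the determinant of a saturated subsheaf of rank $f$ in a sum of copies of $\Sym^b\Omega_U$. So $B_x\cdot\gamma_i\leqslant f\kappa j$ for all $i$, by Lemma \ref{polar}(3). The same holds for the restriction of $B$ to $U\times\{x\}$.

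Every nonzero monomial in $Q^{-1}\pi_*\sH^{n-1}$ is the product of a monomial of degree $d$ from one factor and a class $\gamma_i$ from the other. Its intersection with $B$ is thus at most $2f\kappa j$. This proves (3).
\end{proof}

\subsection{Proof of Theorem \ref{core}}
We now compare jets at a general point of $Y$ with jets over the diagonal, following the idea of \cite{Ope26a} and \cite{LA26}.

\begin{proof}[Proof of Theorem \ref{core}]
Let $C_d,C_n,\kappa_d,\kappa_n$ be the constants of Theorem \ref{mult}. Choose, in this order, integers $N$ and $Q$ and a number $\kappa>0$ such that
\begin{gather*}
N>10\,C_d,\qquad N^d\geqslant4\cdot14^d\,n!\,C_d,\\
Q\geqslant c_d^{\,n-1},\qquad Q^{1/n}>C_nN,\\
\kappa\leqslant\kappa_d,\qquad c_dQ\kappa\leqslant\kappa_n,\qquad 2Nd\kappa\leqslant1.
\end{gather*}
Take $H$ and $\sH$ from Lemmas \ref{polar} and \ref{bundle}.

Theorem \ref{mult} applies on $Z$ to $H/(H^d)^{1/d}$. Since $H^d\geqslant1$, its assertions (1) and (3) remain true when degrees on $Z$ are taken with respect to $H^{d-1}$, as they will be from now on. The theorem also applies on $Y$ to $\sH/(\sH^n)^{1/n}$. Indeed, $Q\leqslant\sH^n\leqslant c_dQ$, so $(\sH^n)^{w/n}\leqslant Q$ for $w<n$, and Lemma \ref{bundle} gives (a) and (b). We conclude that $\varepsilon(\sH;y)\geqslant Q^{1/n}/C_n>N$ at a general point $y$.

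Let $k$ be large and divisible, put $l=Nk$, and let $\rho$ be the rank of $J_l(k\sH)$ on $Y^0$. The group $\mathbb G_m$ acts on $Y$ over $Z\times Z$ by scaling the first summand, and $k\sH$ is linearized. By (J3) there are eigenvectors $s_1,\dots,s_\rho\in H^0(k\sH)$ whose jets form a basis at $y$. So
$$\omega=j_l(s_1)\wedge\dots\wedge j_l(s_\rho)$$
is a nonzero section of $\rho k\sH+eK_{Y^0}$, with $0\leqslant e\leqslant\rho l$ as in (J1). It is an eigenvector, and therefore
$$\operatorname{div}\omega=\pi^*D+b_1S_1+b_2S_2,$$
with $b_1,b_2\geqslant0$ and $D$ effective on $U\times U$.

We first bound the degree of $D$. Put $a_i=e+b_i\geqslant0$. Recall that $K_{Y^0}=\pi^*K_{U\times U}-S_1-S_2$ and $S_i\sim\xi-L_i$. Comparing classes, we get $a_1+a_2=\rho kQ$ and
$$D\sim p_1^*(\rho kH+a_1L+eK_Z)+p_2^*(\rho kH+a_2L+eK_Z).$$
For general $x\in U$, the restriction $D_x$ of $D$ to $\{x\}\times U$ is thus a member of the fixed linear system $|M|$, where $M=\rho kH+a_2L+eK_Z$. By Lemma \ref{polar}, $\deg H\leqslant2$, $\deg QL\leqslant2$ and $\deg K_Z\leqslant d\kappa$. So $\deg M\leqslant5\rho k$, and Theorem \ref{mult}(1) gives
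\begin{equation}\label{upper}
\mult_xD_x\leqslant5\,C_d\,\rho k\quad\text{for general }x.
\end{equation}

We now bound the same multiplicity from below. Over the diagonal of $U\times U$ we have $L_1=L_2$, and $Y$ restricts to $U\times\PP^1$. Let $\Lambda\cong U$ be the constant section given there by $\sigma_1=\sigma_2$. It is disjoint from $S_1\cup S_2$. Its conormal bundle $\mathcal C$ in $Y^0$ has rank $d+1$ and is an extension of $\sO_U$ by $\Omega_U$. Moreover $\sH|_\Lambda=2H+QL$ has degree at most $6$. Hence
$$\mu_{\max}(\Sym^j\mathcal C\otimes\sO_\Lambda(k\sH))\leqslant6k+2l\kappa\leqslant7k\qquad(0\leqslant j<2l).$$
The ranks of these bundles add up to at most $(2l)^{d+1}$. By Theorem \ref{mult}(3), the sections of $k\sH$ which vanish to order at least $2l$ along $\Lambda$ form a subspace of codimension at most
$$C_d(7k)^d(2l)^{d+1}=\frac{2\cdot14^d\,C_d}{N^d}\,l^n\leqslant\frac{l^n}{2\cdot n!}\leqslant\frac\rho2.$$
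A change of basis in the span of $s_1,\dots,s_\rho$ multiplies $\omega$ by a nonzero constant. In a suitable basis, at least $\rho/2$ of the sections vanish to order at least $2l$ along $\Lambda$. By (J2), $\omega$ has order at least $\rho l/2$ at every point of $\Lambda$. Since $\pi$ is smooth and $\Lambda$ avoids $S_1\cup S_2$, we obtain
$$\mult_xD_x\geqslant\mult_{(x,x)}D\geqslant N\rho k/2.$$
As $N>10\,C_d$, this contradicts \eqref{upper}.
\end{proof}

\section{Ampleness of strictly nef divisors}

\noindent It remains to deduce the results of the introduction. We begin with the criterion.

\begin{proof}[Proof of Theorem \ref{criterion}]
Suppose that $L$ is not ample. By the Nakai--Moishezon criterion there are subvarieties $V$ with $\nu(V)<\dim V$. Let $\nu$ be the least value of $\nu(V)$ among them. Strict nefness gives $\nu\geqslant1$. Among the subvarieties with $\nu(V)=\nu<\dim V$, let $Z$ be one of largest dimension $d$.

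Every subvariety $V\supsetneq Z$ has $\nu(V)>\nu$, by the maximality of $d$. Every subvariety $V\subseteq Z$ has $\nu(V)=\min\{\nu,\dim V\}$, by the minimality of $\nu$. This property passes to the normalization $\widetilde Z$. Finally $Z\not\subseteq\Sigma$, because $L|_Z$ is not ample.

The class $\alpha=L^\nu\cdot A^{d-\nu-1}\cdot Z$ lies in $\overline{NE}(X)$ and satisfies $L\cdot\alpha=0$. Theorems \ref{adj} and \ref{core} give
$$(K_X+\Delta)\cdot\alpha\geqslant K_{\widetilde Z}\cdot L^\nu\cdot A^{d-\nu-1}>0,$$
contrary to the hypothesis.
\end{proof}

\begin{proof}[Proof of Theorem \ref{serrano}]
Let $\xi$ be the tautological divisor of $\pi:\PP(E)\to X$. For a curve $C\subset X$ and a divisor $B$ on $X$, we have
\begin{equation}\label{det}
(\xi+\pi^*B)^e\cdot\pi^{-1}(C)=(\det E+eB)\cdot C.
\end{equation}
In particular $\det E$ is nef. On the normalization of a rational curve $C$, the bundle $E$ splits into line bundles of positive degree, so $\det E\cdot C\geqslant e$. By Mori's cone theorem, which holds in every characteristic, $\overline{NE}(X)$ is generated by its $K_X$-nonnegative part and by rational curves with $-K_X\cdot C\leqslant n+1$ (see \cite[Theorem 1.24]{KM98}). Hence $D=eK_X+(n+1)\det E$ is nef.

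The divisor $L=\xi+\pi^*(D+\det E)$ is strictly nef. On a class in $\overline{NE}(\PP(E))$ where $L$ vanishes, the three nef divisors $\xi$, $\pi^*D$ and $\pi^*\det E$ all vanish. So does
$$K_{\PP(E)}=-e\xi+\pi^*(K_X+\det E),$$
which is a linear combination of them. By Theorem \ref{criterion}, $L$ is ample.

Then $L-\pi^*A'$ is ample for some ample $\Q$-divisor $A'$ on $X$, and \eqref{det} shows that $eD+(e+1)\det E-eA'$ is nef. Thus one positive combination of the nef divisors $D$ and $\det E$ is ample, and hence all of them are. For $t>(n+1)/e$, the divisor $K_X+t\det E$ is such a combination.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The determinant of $\bigwedge^rT_X$ is $-\binom{n-1}{r-1}K_X$. Theorem \ref{serrano}, with $t$ large, shows that $-K_X$ is ample. Smooth Fano varieties are rationally chain connected in every characteristic (see \cite[Theorem V.2.13]{Kol96}).
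\end{proof}

\begin{proof}[Proof of Corollary \ref{pn}]
The anticanonical divisor of $\PP(T_X)$ is $n\xi$, where $n=\dim X$. It is strictly nef, hence ample by Theorem \ref{criterion}. So $T_X$ is ample, and $X\cong\PP^n$ by Mori's theorem \cite{Mor79}.
\end{proof}

\noindent A strictly nef divisor is ample on every closed subset of dimension at most one. So Theorem \ref{criterion} needs no assumption on the singularities in the following case.

\begin{corollary}
Let $X$ be a normal projective variety with $K_X$ $\Q$-Cartier, whose singular locus has dimension at most one, for instance a threefold. If $-K_X$ is strictly nef, then it is ample.
\end{corollary}

\begin{remark}
The condition on $\Sigma$ in Theorem \ref{criterion} cannot be dropped. Let $L_0$ be Mumford's strictly nef, non-ample divisor on a surface $S$, and let $A$ be an ample divisor with $A-K_S$ nef. Let $\pi:X=\PP(\sO_S\oplus\sO_S(A))\to S$, with tautological divisor $\xi$ and negative section $S_-$. Then $-(K_X+2S_-)=\pi^*(A-K_S)$ is nef. The divisor $\xi+\pi^*L_0$ is strictly nef, but its restriction to $S_-$ is $L_0$. We do not know whether sharp $F$-purity can be replaced by the klt condition when $p>0$. The hypothesis on singularities is used only in Lemma \ref{fadj}.
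\end{remark}

\end{document}
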